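\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theorem}{Theorem}
\newtheorem{hypothesis}{Hypothesis}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\epsilon}
\newcommand{\dd}{\mathrm{d}}

\title{Fluctuation exponents for directed polymer models with heavy tails}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In this paper, we study directed polymers in dimension $d+1$, at a fixed positive or zero temperature, whose weights have a power-law tail of index $\alpha>d+1$. A Flory argument predicts the fluctuation exponent $(d+2)/(2\alpha-d)$ and the wandering exponent $(\alpha+1)/(2\alpha-d)$.

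We prove these values for $d+1<\alpha\le 2d+3$, and the upper bounds $1/3$ and $2/3$ for larger $\alpha$. In dimension $1+1$ this covers the whole predicted range $2<\alpha\le5$, and shows that the free energy concentrates on the scale $n^{1/3+o(1)}$ exactly when $\alpha\ge5$. The results are unconditional for the Gaussian walk in a Poissonian potential. On the lattice we assume that the limiting free energy is curved, although in the plane the upper bounds hold at almost every tilt without this assumption.
\end{abstract}

\section{Introduction}
In this paper, we determine the size of the fluctuations of the free energy for a family of directed polymers with no integrable structure. For the four stationary beta-gamma polymers, the first of which is Sepp\"al\"ainen's log-gamma model \cite{S}, Noack and Sosoe \cite{NS} bounded every central moment on the scale $n^{1/3+\eps}$. Sharp upper tails for these models were later found in \cite{LS}. Two questions follow: whether such bounds survive without integrability, and how heavy the tail of the weights can be before they fail.

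Physicists have a precise answer to the second question. Suppose that a weight exceeds $w$ with probability about $w^{-\alpha}$. A path of length $n$ that moves a distance $n^\xi$ off its course pays $n^{2\xi-1}$, and the largest weight within its reach has size $n^{(1+d\xi)/\alpha}$. Equating the two gives the fluctuation and wandering exponents
\begin{equation}\label{eq:flory}
\chi_\alpha=\frac{d+2}{2\alpha-d},\qquad \xi_\alpha=\frac{\alpha+1}{2\alpha-d}.
\end{equation}
This Flory argument goes back to Zhang \cite{Z} and Krug \cite{K}. For $d=1$, the values \eqref{eq:flory} are conjectured to hold for $2<\alpha\le5$ and to give way to the KPZ exponents at $\alpha=5$. See Biroli, Bouchaud and Potters \cite{BBP}, and \cite{GLBR} for numerical evidence.

Rigorous work has treated the range $\alpha<d+1$, where the largest weights determine the leading order \cite{HM,AL,BT}, and temperatures that diverge with $n$ \cite{DZ,BL}. At fixed temperature and for $\alpha>d+1$, we know of no model in which \eqref{eq:flory} has been proved. In this range the bulk of the weights contributes order $n$ to the free energy, and one has to show that its fluctuations are at most $n^{\chi_\alpha}$. Near $\alpha=5$ this requires the sharp KPZ upper bound for a model that is not integrable. For general light-tailed weights, the classical bound is $\sqrt{n/\log n}$ \cite{BKS,AZ}. A small power was recently gained for rotationally invariant first passage percolation \cite{BSS}; see also \cite{AB}. The exponent $1/3$ is known for some non-integrable diffusions that have product invariant measures \cite{LNS}.

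Here, we prove \eqref{eq:flory} in every dimension whenever $1/3\le\chi_\alpha<1$. As in \cite{NS}, we improve an exponent step by step using two inequalities. One bounds the wandering by the fluctuations, and is essentially due to Newman and Piza \cite{NP}. The other bounds the fluctuations by the square root of the wandering. In \cite{NS} it comes from exact formulas for the stationary model. We replace these formulas by a coupling that translates the environment on one side of a competition interface. The coupling can be started at any scale, in particular at the scale of the largest relevant weight. The closest earlier statements that we know are the exact identities for spatial covariances in the O'Connell--Yor polymer \cite{RSZZ} and the directed landscape \cite{GQX}, which rest on Gaussian integration by parts.

\subsection{The polymer models}
Fix $d\ge1$, an inverse temperature $\beta\in(0,\infty]$, and a probability law $\nu$ on $[0,\infty)$. At each time $t\ge1$ we place, independently, a set $\Pi_t$ of points in a space $\X$. The points carry independent marks of law $\nu$. A step $z$ of the path costs $V(z)$. We consider two choices.
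\begin{itemize}
\item \textbf{Lattice model (L)}: $\X=\Pi_t=\Z^d$. The cost $V$ is finite exactly on a finite set $\mathcal R$ whose differences generate $\Z^d$. Up-right paths correspond to $\mathcal R=\{0,e_1,\dots,e_d\}$. Simple random walk is included after a change of coordinates.
\item \textbf{Poisson model (P)}: $\X=\R^d$, the set $\Pi_t$ is a Poisson process of unit intensity, and $V(z)=|z|^2/2$. This is a discrete-time relative of the polymer in \cite{CY}; see also \cite{BaL}.
\end{itemize}
The weight $\omega_t(x)$ is the largest mark among the points of $\Pi_t$ at distance less than $1$ from $x$, or $0$ if there is none. In (L), the weights are thus i.i.d.\ with law $\nu$. Integrals over $\X$ refer to counting measure in (L) and to Lebesgue measure in (P).

For a path $\gamma=(\gamma_0,\dots,\gamma_n)$ with $\gamma_0=0$ and a \emph{tilt} $h\in\R^d$, define the action and the free energy by
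\[
S(\gamma)=\sum_{s=1}^n\big(\omega_s(\gamma_s)-V(\gamma_s-\gamma_{s-1})\big),\qquad
F_n(h)=\frac1\beta\log\int e^{\beta(S(\gamma)+h\cdot\gamma_n)}\,\dd\gamma_1\cdots\dd\gamma_n .
\]
The point-to-point free energy $G_n(y)$ is defined in the same way, with $h=0$, with $\gamma_n=y$ fixed, and with the last weight omitted. The normalized integrand in $F_n(h)$ is the quenched polymer measure. Its average over the environment is the annealed measure $P_n^h$, with expectation $E_n^h$. For $\beta=\infty$, we read $\beta^{-1}\log\int e^{\beta(\cdot)}$ as a supremum. The quenched measure is then any measurable choice of a law on paths that come within $1$ of the supremum.

Throughout, we assume that for some finite $\alpha>d+1$,
\begin{equation}\label{eq:tail}
\nu(w,\infty)\le w^{-\alpha+o(1)}\qquad\text{as }w\to\infty .
\end{equation}
Then $F_n(h)/n$ converges in probability to a convex function $\Lambda(h)$; see Proposition \ref{prop:base}. We put $g(v)=\inf_h(\Lambda(h)-h\cdot v)$. Where $\Lambda$ is differentiable, we define the velocity and the transversal displacement by
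\[
v(h)=\nabla\Lambda(h),\qquad M_n=\max_{s\le n}|\gamma_s-sv(h)| .
\]

\begin{hypothesis}\label{hyp}
The function $\Lambda$ is differentiable on an open convex set $\cO$, and there are $c,C>0$ such that
\[
c|k|^2\le\Lambda(h+k)-\Lambda(h)-v(h)\cdot k\le C|k|^2\qquad\text{whenever }h,\,h+k\in\cO .
\]
\end{hypothesis}

\emph{In model (P), Hypothesis \ref{hyp} always holds with $\cO=\R^d$.} Indeed, the shear $\gamma_s\mapsto\gamma_s+sh$ preserves the law of the environment, so $\Lambda(h)=\Lambda(0)+|h|^2/2$. In model (L) it is the usual unproved curvature assumption. For recent progress on the regularity of lattice shape functions, see \cite{JRS}.

\subsection{Main Results}
Set
\[
\chi=\max\{\chi_\alpha,1/3\},\qquad \xi=(1+\chi)/2 .
\]
Note that $(\chi,\xi)=(\chi_\alpha,\xi_\alpha)$ exactly when $\alpha\le2d+3$. In the first two theorems, $K$ is a compact subset of $\cO$, and $\Delta_n$ denotes either of
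\[
F_n(h)-n\Lambda(h)\quad(h\in K),\qquad G_n(y)-ng(y/n)\quad(y/n\in v(K)).
\]
The estimates are uniform in $h$ and $y$.

\begin{theorem}\label{thm:main}
Consider model (P), or model (L) under Hypothesis \ref{hyp}. Let $0<p<\alpha-d/2$. Then
\begin{equation}\label{eq:upper}
\E|\Delta_n|^p\le n^{p\chi+o(1)}\qquad\text{and}\qquad E_n^h[M_n^{2p}]\le n^{2p\xi+o(1)} .
\end{equation}
If \eqref{eq:tail} is an equality and $\alpha\le2d+3$, then
\begin{equation}\label{eq:exact}
\inf_{z\in\R}\E|\Delta_n-z|^p=n^{p\chi_\alpha+o(1)}\qquad\text{and}\qquad E_n^h[M_n^{2p}]=n^{2p\xi_\alpha+o(1)} .
\end{equation}
\end{theorem}

For example, if $d=1$ and the tail index is $\alpha\in(5/2,5]$, the variance of the free energy is $n^{6/(2\alpha-1)+o(1)}$. If $\nu$ has moments of all orders, then \eqref{eq:upper} holds for every $p$ with $\chi=1/3$, as in \cite{NS}. We deduce Theorem \ref{thm:main} from tail estimates, which are sharp for every $\alpha>d+1$.

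\begin{theorem}\label{thm:tails}
Consider the same models. Let $\chi<a<1$ and $\kappa(a)=\alpha a-1-d(1+a)/2$. Then $\P(\Delta_n<-n^a)$ decays faster than any power of $n$, and
\begin{equation}\label{eq:tails}
\P(\Delta_n>n^a)\le n^{-\kappa(a)+o(1)},\qquad P_n^h\big(M_n>n^{(1+a)/2}\big)\le n^{-\kappa(a)+o(1)} .
\end{equation}
If \eqref{eq:tail} is an equality, then so are both bounds in \eqref{eq:tails}.
\end{theorem}

For the standard planar polymer and the corner growth model, the upper bounds need no curvature assumption.

\begin{theorem}\label{thm:planar}
Consider model (L) with $d=1$ and $\mathcal R=\{0,1\}$, where $\nu$ satisfies \eqref{eq:tail} and is not a point mass. For Lebesgue-almost every $h$, the bounds \eqref{eq:upper} and \eqref{eq:tails} hold with $\Delta_n=F_n(h)-n\Lambda(h)$.
\end{theorem}

We do not identify limiting distributions. For $\alpha>2d+3$ we prove no lower bound matching \eqref{eq:upper}; one is expected only when $d=1$.

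\subsection{Outline of the paper}
In Section \ref{sec: prelim} we truncate the weights and prove concentration with some exponent less than $1$. Section \ref{sec: coupling} contains the coupling. It shows that if the spatial increments of the free energy are at most $W$ at distance $r$, then they are essentially at most $W\sqrt k$ at distance $kr$.

In Section \ref{sec: curvature} we use curvature to turn concentration into bounds on the wandering and on the increments. In Section \ref{sec: moments} we combine these results to lower the exponent, and prove Theorems \ref{thm:main} and \ref{thm:tails}. Theorem \ref{thm:planar} is proved in the appendix.

\section{Preliminaries and notation}\label{sec: prelim}
\subsection{Notation}
The constants $c,C>0$ may depend on the model, on $\beta$, on fixed exponents and on a compact set of tilts. We always take $n$ large. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability $O(n^{-D})$ for every $D$. Borrowing a convention from random matrix theory, we write $X\prec Y$ if $|X|\le n^\eps Y$ w.o.p.\ for every $\eps>0$. Such statements are uniform in all parameters, with tilts restricted to compact sets.

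A superscript $W$ means that $\omega$ is replaced by $\omega\wedge W$. We write $F^W_{s,t}(x,h)$ for the free energy of paths that start from $x$ at time $s$ and end at time $t$, with tilt $h\cdot(\gamma_t-x)$. We define $G^W_{s,t}(x,y)$ similarly, and drop $s$ and $x$ when they are $0$.

For a set $A$ of paths, $F[A]$ is the free energy restricted to $A$. We call $A$ \emph{negligible} for $F$ if $F[A]\le F-n^c$. A union of polynomially many negligible sets is negligible, and removing a negligible set changes $F$ by $O(e^{-n^c})$.

We will use three elementary facts. In the first two, $W\le n$ and $t-s\le n$.
\begin{itemize}
\item[(F1)] We have $-Cn\le F^W_{s,t}(x,h)\le Cn^2$. The paths with a step longer than $n^2$ have restricted free energy at most $-n^3$, also when the endpoint is fixed. We discard them without comment.
\item[(F2)] The function $F^W_{s,t}(x,h)$ is convex in $h$. In (P), it is convex in $x$ after adding $|x|^2/2$. By (F1), it is therefore $Cn^2$-Lipschitz. By stationarity and a union bound over a fine net, a bound of type $\prec$ on these free energies holds simultaneously for all times, tilts and starting points of size at most $n^{10}$.
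\item[(F3)] If $t$ is large and $y/t$ lies in a compact subset of the interior of the convex hull of $\{V<\infty\}$, then $G^W_t(y)\ge-Ct$. In (P) this is a Gaussian integral. In (L), write $(t,y)=\sum_{z\in\mathcal R}n_z(1,z)$ with real $n_z\ge ct$. Since the vectors $(1,z)$ generate $\Z^{d+1}$, bounded changes make the $n_z$ integers. Thus some path reaches $y$.
\end{itemize}

\subsection{The weight collected by a path}
For a path with $t$ steps, put
\[
|\gamma|=t+\sum_s|\gamma_s-\gamma_{s-1}|,\qquad \cE(\gamma)=\tfrac12\sum_s|\gamma_s-\gamma_{s-1}|^2 .
\]
Then $|\gamma|\le t+\sqrt{2t\cE}$. The next lemma is a form of the greedy lattice animal bound \cite{CGGK,M}.

\begin{lemma}\label{lem:animal}
There is $c_0>0$ such that for $N\ge2$, with probability at least $1-Ce^{-\log^2N}$, every path from the origin and all $1\le w\le W$ satisfy
\[
\sum_s\big(\omega_s(\gamma_s)\wedge W-w\big)_+\le Cw^{-c_0}|\gamma|+CW(\log^2N+\log W).
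\]
\end{lemma}
\begin{proof}
Choose $c_0>0$ with $(1+c_0)(d+1)<\alpha$. For $j\ge0$, tile space-time by cubes of side $\tau_j=\lceil2^{j(1+c_0)}\rceil$. The expected number of marks above $2^j$ in one cube is bounded. There are at most $C^k$ connected sets of $k$ cubes containing the origin. By a Chernoff bound and a sum over $j$ and $k$, with the stated probability each such set contains at most $Ck+j+\log^2N$ marks above $2^j$.

The unit neighborhood of the linearly interpolated path is covered by such a set, with $k\le C(1+|\gamma|/\tau_j)$. Hence
\[
\#\{s:\omega_s(\gamma_s)>2^j\}\le C\big(|\gamma|/\tau_j+j+\log^2N\big).
\]
Multiply by $2^j$ and sum over $w/2<2^j<W$.
\end{proof}

\begin{lemma}\label{lem:apriori}
\emph{(i)} Let $d+1<\alpha'<\alpha$ and $u\ge n$. Outside an event of probability $Cn^{1+d/2}u^{d/2-\alpha'}$, we have $F_n(h)\le Cu$ and $F_n(h)[\cE>Cu]\le F_n(h)-u$.

\emph{(ii)} Let $a<1$, $W\le n^a$ and $t\le n$. Then w.o.p.\ the set $\{\cE>Cn\}$ is negligible for $F_t^W(h)$.
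\end{lemma}
\begin{proof}
Choose $\eps>0$ with $\alpha'<(1-\eps)\alpha$. By a first moment bound, outside an event of the probability stated in (i),
\[
\omega_s(x)\le(u+|x|^2/n)^{1-\eps}\qquad\text{for all }s\le n\text{ and }x\in\X.
\]
Since $|\gamma_s|^2\le2n\cE$, all weights on $\gamma$ are then at most $(u+2\cE)^{1-\eps}$. Apply Lemma \ref{lem:animal} with this value of $W$, with $w=1$ and with $N=u$. By Young's inequality, every path satisfies
\[
S(\gamma)+h\cdot\gamma_n\le Cu-\cE/2 .
\]
In (L) we have also used $\cE\le Cn$. Now (i) follows from $\int e^{-\beta\cE/4}\dd\gamma\le C^n$ and $F_n(h)\ge-Cn$. For (ii), take $u=n$ and $\eps\le1-a$, so that the bound on the weights is automatic.
\end{proof}

\subsection{A first concentration bound}
For $0<a<1$, let $\mathrm H(a)$ be the statement
\[
F_t^{n^a}(h)-t\Lambda(h)\prec n^a\qquad\text{for }t\le n\text{ and }h\in\cO .
\]
To prove it, we only need concentration around some deterministic value.

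\begin{lemma}\label{lem:means}
Let $0<a<1$. Suppose that there are deterministic numbers $f_n(t,h)$ such that
\[
F_t^W(h)-f_n(t,h)\prec n^a\qquad\text{for }t\le n\text{ and }n^a/2\le W\le n^a .
\]
Then $\lambda(h)=\lim_nf_n(n,h)/n$ exists, and $F_t^{n^a}(h)-t\lambda(h)\prec n^a$ for $t\le n$.
\end{lemma}
\begin{proof}
Fix $0<\eps<1-a$, put $\delta=n^{a+\eps}$, and omit $h$. By (F1), the difference $F^W_{s+t}-F^W_s$ lies, up to $o(1)$, between the infimum and the supremum of $F^W_{s,s+t}(y)$ over $|y|\le n^3$. By (F2), it follows that
\[
|f_n(s+t)-f_n(s)-f_n(t)|\le\delta\qquad\text{for }s+t\le n .
\]
Let $\lambda_n=f_n(n)/n$, $\psi(t)=f_n(t)-t\lambda_n$ and $\Psi=\max_{t\le n}|\psi(t)|$. For $t\le n/2$ we have $|\psi(t)|\le(\Psi+\delta)/2$, and for larger $t$ we have $|\psi(t)|\le|\psi(n-t)|+\delta$. Thus $\Psi\le3\delta$.

If $n\le n'\le2n$, the level $W=n^a$ is allowed at both scales, so $|f_{n'}(n)-f_n(n)|\le\delta$. Therefore $|\lambda_{n'}-\lambda_n|\le C\delta/n$. Summing over dyadic scales shows that $\lambda_n$ converges, with error at most $C\delta/n$.
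\end{proof}

\begin{proposition}\label{prop:base}
For every $h\in\R^d$, the ratio $F_n(h)/n$ converges in probability to a constant $\Lambda(h)$. For all $a<1$ close enough to $1$, the statement $\mathrm H(a)$ holds with $\R^d$ in place of $\cO$.
\end{proposition}
\begin{proof}
Let $w=n^{1/4}$. Changing one of the sets $\Pi_s$ changes $F_t^w$ by at most $w$. By the bounded differences inequality, $F^w_t-\E F_t^w\prec n^{3/4}$. For $w\le W\le n^a$, Lemmas \ref{lem:animal} and \ref{lem:apriori}(ii) give
\[
F_t^W-F_t^w\prec n^{1-c_0/4}+W .
\]
So Lemma \ref{lem:means} applies when $a$ is close to $1$, and $F_n^{n^a}/n$ converges.

By Lemma \ref{lem:apriori}(i), with probability tending to $1$, the paths that leave $\{|x|\le Cn\}$ are negligible for $F_n$. If $a>(d+1)/\alpha$, then with probability tending to $1$ no weight in that region exceeds $n^a$ up to time $n$. On these events $F_n=F_n^{n^a}+o(1)$.
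\end{proof}

\section{Coupling of polymer environments}\label{sec: coupling}
\subsection{Ratios of partition functions}
In this subsection $\beta<\infty$, and the step weight is a general bounded, continuous and integrable function $q:\X\to(0,\infty)$. Let $Y_s=e^{\beta(\omega_s\wedge W)}$, and define
\[
u_1^x=q(\cdot-x),\qquad u^x_{s+1}=q*(Y_su_s^x),\qquad Z_t(x)=\int Y_tu_t^x .
\]
Thus $Z_t(x)$ is the partition function of paths with $t$ steps from $x$.

\begin{proposition}\label{prop:ratio}
Let $A\ge\max\{1,\beta W\}$ and $r\ge2d$. Suppose that
\begin{equation}\label{eq:harnack}
q(z+e)\ge e^{-A}q(z)\qquad\text{for all }z,e\in\X\text{ with }|e|\le2r .
\end{equation}
There are $c,C>0$, depending only on $d$, such that for all $t\ge1$, $x\in\X$ and $|\theta|\le c/A$,
\[
\E\big[(Z_t(x)/Z_t(0))^\theta\big]\le\exp\big(C\theta^2A^2(1+|x|/r)\big).
\]
\end{proposition}

\begin{proof}
Fix a vector $e\in\X$ with $|e|\le r$ and a number $\zeta>0$. Put $\eta=\exp(-3A)$, and consider the signed solution
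\[
f_s=u_s^0-(\zeta/\eta)\,u_s^x .
\]
Write $f_s^\pm$ for its positive and negative parts. Then $f_s=P_s-N_s$, where
\[
P_1=q,\qquad N_1=(\zeta/\eta)\,q(\cdot-x),\qquad P_{s+1}=q*(Y_sf_s^+),\qquad N_{s+1}=q*(Y_sf_s^-).
\]
Both $P_s$ and $N_s$ inherit property \eqref{eq:harnack} from $q$.

\smallskip
\emph{Step 1: a new environment.} Let $U_s$ be the set of points at distance less than $1$ from $\{f_s>0\}$. Define the marked point set $\tilde\Pi_s$ as follows.
\begin{itemize}
\item On $U_s$, it agrees with $\Pi_s$.
\item On $\{y:y\notin U_s,\ y-e\notin U_s\}$, it agrees with the translate $\Pi_s+e$.
\item On the rest of $\X$, it is sampled independently.
\end{itemize}
The set $U_s$ is determined by the times before $s$, and the first two rules read $\Pi_s$ on disjoint sets. Given the past, $\tilde\Pi_s$ therefore has the law of $\Pi_s$. So the new environment has the same law as the old one. We mark its quantities with a tilde.

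\smallskip
\emph{Step 2: a pointwise comparison.} Let $\tilde u_s=\tilde u_s^0+\zeta\tilde u_s^{x+e}$. We claim that for all $s$ and $y$,
\begin{align}
\tilde u_s(y)&\ge P_s(y)+\eta N_s(y-e),\label{eq:pre}\\
(\tilde Y_s\tilde u_s)(y)&\ge (Y_sf_s^+)(y)+\eta\,(Y_sf_s^-)(y-e).\label{eq:post}
\end{align}
For $s=1$, \eqref{eq:pre} is an equality. Convolving \eqref{eq:post} with $q$ gives \eqref{eq:pre} at time $s+1$. It remains to deduce \eqref{eq:post} from \eqref{eq:pre}. We omit the index $s$.

We have $P=f^++P\wedge N$ and $\tilde Y\ge1$. Also $\tilde Y=Y$ on $\{f>0\}$. Hence
\[
(\tilde Y\tilde u)(y)\ge(Yf^+)(y)+(P\wedge N)(y)+\eta\,\tilde Y(y)N(y-e).
\]
Since $f^-\le N$, it suffices to show that one of the last two terms is at least $\eta\,(YN)(y-e)$.

Suppose first that $y$ and $y-e$ are both at distance at least $2$ from $\{f>0\}$. The open unit balls around them then avoid $U$. So $\tilde Y(y)=Y(y-e)$, and the last term suffices.

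Otherwise there is a point $y^*$ with $P(y^*)>N(y^*)$ within distance $r+2\le2r$ of both $y$ and $y-e$. By \eqref{eq:harnack},
\[
P(y)\ge e^{-A}P(y^*)\ge e^{-A}N(y^*)\ge e^{-2A}N(y-e),\qquad N(y)\ge e^{-A}N(y-e).
\]
As $Y\le e^A$, this gives $(P\wedge N)(y)\ge\eta\,(YN)(y-e)$. The claim is proved.

\smallskip
\emph{Step 3: integration over $\zeta$.} Integrating \eqref{eq:post} over $y$ at time $t$ gives
\[
\tilde Z_t(0)+\zeta\tilde Z_t(x+e)\ge\big(Z_t(0)-\zeta Z_t(x)/\eta\big)_++\big(\zeta Z_t(x)-\eta Z_t(0)\big)_+ .
\]
Let $R(x)=Z_t(x)/Z_t(0)$, which lies between $e^{-tA}$ and $e^{tA}$. Take logarithms and expectations, and use Step 1. We obtain
\begin{equation}\label{eq:loss}
\E\log(1+\zeta R(x))-\E\log(1+\zeta R(x+e))\le\E\,\Phi(\zeta R(x)),
\end{equation}
where
\[
\Phi(\rho)=\log\frac{1+\rho}{(1-\rho/\eta)_++(\rho-\eta)_+}\ge0 .
\]
We have $\Phi(\rho)\le C\rho/\eta$ for $\rho\le\eta/2$, and $\Phi(\rho)\le C/\rho$ for $\rho\ge2$. In between, the denominator is at least $\eta|1-\rho/\eta|$, so
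\[
\Phi(\rho)\le CA+\big(-\log|1-\rho/\eta|\big)_+ .
\]
This middle range has logarithmic length $O(A)$, and the singularity is integrable. Therefore, for $0<\theta\le1/(2A)$,
\[
\int_0^\infty\Phi(\rho)\rho^{-\theta-1}\dd\rho\le CA^2,\qquad\text{whereas}\qquad
\int_0^\infty\log(1+\rho)\rho^{-\theta-1}\dd\rho=\frac{\pi}{\theta\sin\pi\theta}\ge\frac1{\theta^2}.
\]
Integrating \eqref{eq:loss} against $\zeta^{-\theta-1}\dd\zeta$ now yields
\[
(1-CA^2\theta^2)\,\E R(x)^\theta\le\E R(x+e)^\theta .
\]
We can go from $x$ to $0$ in $C(1+|x|/r)$ steps of length at most $r$, and $R(0)=1$. This proves the bound for $\theta>0$. For $\theta<0$, note that $1/R(x)$ has the law of $R(-x)$.
\end{proof}

\subsection{Application to spatial increments}
The step weights of our models do not satisfy \eqref{eq:harnack}. We enforce this property by allowing extra jumps, at a cost so high that they hardly contribute.

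\begin{corollary}\label{cor:sqrt}
Consider (L) or (P) with $\beta\in(0,\infty]$, and let $W,r\in[n^c,n]$. Suppose that
\[
F_t^W(x,h)-F_t^W(0,h)\prec W\qquad\text{for }t\le n\text{ and }|x|\le r .
\]
Then
\[
F_t^W(x,h)-F_t^W(0,h)\prec W\sqrt{1+|x|/r}\qquad\text{for }t\le n\text{ and }|x|\le n^2 .
\]
\end{corollary}

\begin{proof}
First let $\beta<\infty$. The constants below are uniform for $\beta$ bounded away from $0$. Put $L=n^\eps W$ and
\[
q_0(z)=e^{\beta(h\cdot z-V(z))},\qquad j(z)=e^{-\beta L(1+|z|/r)},\qquad q=q_0+j*q_0 .
\]
A translation of length at most $2r$ changes $j*q_0$ by a factor of at most $e^{2\beta L}$.We also have $q_0\le e^{3\beta L}j*q_0$. In (L) this is clear. In (P), Jensen's inequality shows that the average of $q_0$ over a unit ball is at least $e^{-\beta/2}$ times its value at the center, which suffices. So $q$ satisfies \eqref{eq:harnack} with $A=6\beta L$. Proposition \ref{prop:ratio}, with $\theta=\pm c/(A\sqrt{1+|x|/r})$, gives
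\begin{equation}\label{eq:hat}
\beta^{-1}\log\big(Z_t(x)/Z_t(0)\big)\prec L\sqrt{1+|x|/r}.
\end{equation}

It remains to compare $Z_t$ with the true partition function $Z^0_{0,t}$, where $Z^0_{s,t}(x)=\exp(\beta F^W_{s,t}(x,h))$. Clearly $Z_t\ge Z^0_{0,t}$. Think of a $q$-step as an optional jump of weight $j$, followed by a $q_0$-step. Paths with a jump or a step longer than $n^5$ contribute at most $\exp(\beta(Cn^2-n^4/2))\le Z^0_{0,t}$. All other paths stay within distance $n^7$ of the origin.

By the hypothesis, (F2) and the triangle inequality, w.o.p.
\[
F^W_{s,t}(y+z,h)-F^W_{s,t}(y,h)\le\tfrac12L(1+|z|/r)\qquad\text{for }s\le t,\ |y|\le n^7,\ |z|\le n^5 .
\]
On this event,
\[
\int_{|z|\le n^5}j(z)Z^0_{s,t}(y+z)\,\dd z\le Z^0_{s,t}(y)\int\sqrt j\le\frac1nZ^0_{s,t}(y).
\]
By backward induction on $s$, the remaining paths contribute at most $(1+1/n)^tZ^0_{0,t}$. Thus $Z_t(x)\le4Z^0_{0,t}(x)$ for $|x|\le n^2$, and \eqref{eq:hat} gives the result.

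For $\beta=\infty$, it is enough to check that the free energies are within $1$ of those at $\beta'=n^4$. They are smaller by at most $Cn^2/\beta'$, by (F1) and the inequality $\int e^{\beta'\phi}\le e^{(\beta'-1)\sup\phi}\int e^\phi$. In (L) they are never larger. In (P), take a path within $1/2$ of the supremum; its steps are $O(n)$. Each of its points lies in a set of diameter $O(n^{-3})$ and volume at least $cn^{-3d}$ on which the weight is no smaller. Integrating over these sets loses only $o(1)$.
\end{proof}

\section{Consequences of curvature}\label{sec: curvature}
In this section and the next we assume Hypothesis \ref{hyp}. Then $h\mapsto v(h)$ is a homeomorphism onto an open set, which in (L) lies in the convex hull of $\mathcal R$. Moreover $g(v(h))=\Lambda(h)-h\cdot v(h)$, and the lower bound in Hypothesis \ref{hyp} gives
\begin{equation}\label{eq:g}
g(v')\ge\Lambda(h)-h\cdot v'-C|v'-v(h)|^2\qquad\text{for }h\in\cO,\ v'\in v(\cO).
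\end{equation}

\subsection{Wandering and increments}
Part (a) below is the argument of \cite{NP}. The dyadic decomposition in part (c) follows Newman \cite{N}.

\begin{proposition}\label{prop:geom}
Let $0<a<1$, $n^c\le m\le n$ and $W\le n$. Put $\sigma(t)=(t\vee m)^a$ and $\ell(t)=\sqrt{t\sigma(t)}$. Suppose that
\begin{equation}\label{eq:input}
F_t^W(h)-t\Lambda(h)\prec\sigma(t)\qquad\text{for }t\le n\text{ and }h\in\cO .
\end{equation}
Fix a compact $K\subset\cO$ and a small $\eps>0$. Then w.o.p.\ the following hold for all $h\in K$ and $t\le n$.
\begin{itemize}
\item[(a)] The set $\{\max_{s\le t}|\gamma_s-sv(h)|>n^\eps\ell(n)\}$ is negligible for $F^W_t(h)$.
\item[(b)] If $t\ge m/3$, $s\le n$, $|x|\le n^2$ and $(y-x)/t\in v(K)$, then
\[
\big|G^W_{s,s+t}(x,y)-tg((y-x)/t)\big|\le n^{5\eps}\sigma(t).
\]
\item[(c)] If $|x|\le\ell(m)$, then $F^W_t(x,h)\ge F^W_t(0,h)-n^{7\eps}m^a$.
\end{itemize}
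\end{proposition}

\begin{proof}
We omit $W$. By (F2), we may assume that
\[
|F_{s,s+t}(x,h)-t\Lambda(h)|\le n^\eps\sigma(t)
\]
for all $s,t\le n$, all $|x|\le n^4$, and all $h$ in a neighborhood of $K$. The rest of the proof is deterministic. Removing the last step of a path shows that, for every $y$,
\begin{equation}\label{eq:p2pupper}
G_{s,s+t}(x,y)+h\cdot(y-x)\le F_{s,s+t-1}(x,h)+C\le t\Lambda(h)+2n^\eps\sigma(t).
\end{equation}

\emph{Part (a).} Let $s\le t$ and $n^\eps\ell(t)\le\rho\le n^{-\eps}t$. We claim that
\begin{equation}\label{eq:tilt}
F_s(h)\big[|\gamma_s-sv(h)|>\rho\big]\le s\Lambda(h)-c\rho^2/t .
\end{equation}
Indeed, each such path satisfies $k\cdot(\gamma_s-sv(h))>|k|\rho/\sqrt d$ for one of the $2d$ coordinate vectors $k$ of length $c'\rho/t$. The paths belonging to a given $k$ have free energy at most
\[
F_s(h+k)-sk\cdot v(h)-|k|\rho/\sqrt d\le s\Lambda(h)+Ct|k|^2+n^\eps\sigma(t)-|k|\rho/\sqrt d .
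\]
For small $c'$ this proves \eqref{eq:tilt}. The same bound holds from every starting point that we consider. To obtain (a), use \eqref{eq:tilt} with $n$ in place of $t$ and $\rho=n^\eps\ell(n)$. Then add the upper bound on $F_{s,t}(\gamma_s,h)$, and take a union over $s$.

\smallskip
\emph{Part (b).} The upper bound is \eqref{eq:p2pupper}. For the lower bound we steer the path toward $y$. Let $t_0=t$ and $t_{i+1}=\lceil t_i/2\rceil$. Call $t_ig((y-x)/t_i)-G(x,y)$ the \emph{deficit} of a segment of duration $t_i$ from $x$ to $y$.

Suppose that $t_i\ge n^{4\eps}\sigma(t_i)$. Choose $h$ with $v(h)=(y-x)/t_i$, and let $\tau=t_i-t_{i+1}$. Keep only the paths whose position $y'$ after $\tau$ steps is within $n^\eps\ell(t_i)$ of $x+\tau v(h)$. By \eqref{eq:tilt}, these first $\tau$ steps have $h$-tilted free energy at least $\tau\Lambda(h)-2n^\eps\sigma(t_i)$. The velocity $(y-y')/t_{i+1}$ of the remaining segment differs from $v(h)$ by at most
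\[
2n^\eps\ell(t_i)/t_i\le2n^{-\eps}.
\]
By \eqref{eq:g}, the deficit of the whole segment exceeds the largest deficit of the remaining segments by at most $Cn^{2\eps}\sigma(t_i)$.

After $O(\log n)$ repetitions we have $t_i<n^{4\eps}\sigma(t_i)$, and all velocities are still within $o(1)$ of $v(K)$. By (F3), the last deficit is at most $Ct_i$. The total is less than $n^{5\eps}\sigma(t)$.

\smallskip
\emph{Part (c).} The claim is immediate for $t\le m$. Otherwise, let $J$ be the last index with $t_J>m$. By \eqref{eq:tilt}, we may discard the paths with $|\gamma_t-tv(h)|>n^\eps\ell(t)$.

Let $i<J$, and fix $\gamma_{t_i}=y$, where $y/t_i=v(h')$ is within $o(1)$ of $v(h)$. Consider the set of initial segments with
\[
|\gamma_{t_{i+1}}-t_{i+1}v(h')|>n^{3\eps}\ell(t_i).
\]
By \eqref{eq:tilt} and \eqref{eq:p2pupper} with tilt $h'$, the restriction of $G_{t_i}(y)$ to this set is at most $t_ig(y/t_i)-cn^{6\eps}\sigma(t_i)$. By (b), applied to a slightly larger compact set, the set is negligible for $G_{t_i}(y)$. This holds for every such $y$, so we may discard these paths from $F_t(h)$.

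We do so for $i=0,\dots,J-1$ in turn. The numbers $\ell(t_i)/t_i$ increase geometrically. Hence, with $\tau=t_J\le2m$, all remaining paths satisfy
\[
|\gamma_\tau-\tau v(h)|\le Cn^{3\eps}\ell(m).
\]
For $y$ in this range and $|x|\le\ell(m)$, part (b), \eqref{eq:g} and \eqref{eq:p2pupper} give
\[
G_\tau(x,y)+h\cdot(y-x)\ge\tau\Lambda(h)-Cn^{6\eps}m^a\ge G_\tau(0,y)+h\cdot y-C'n^{6\eps}m^a .
\]
Adding $F_{\tau,t}(y,h)$ and the weight at $(\tau,y)$, and integrating over $y$, proves (c).
\end{proof}

\subsection{Removing large weights}
Define
\[
b=b(a)=\frac{1+d(1+a)/2}{\alpha},\qquad\text{so that}\qquad a-b=\Big(1-\frac d{2\alpha}\Big)(a-\chi_\alpha).
\]
Thus $n^b$ is roughly the largest weight in a tube of length $n$ and radius $n^{(1+a)/2}$. The Flory exponent enters the proof through the fact that $b<a$ exactly when $a>\chi_\alpha$.

\begin{lemma}\label{lem:trunc}
Let $\chi_\alpha<a<1$, and assume $\mathrm H(a)$. Then for $t\le n$ and $n^b\le W\le W'\le n^a$,
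\[
F_t^{W'}(h)-F_t^W(h)\prec W' .
\]
\end{lemma}
\begin{proof}
Let $\cT=\{\max_s|\gamma_s-sv(h)|\le n^{(1+a)/2+\eps}\}$. The expected number of marks above $n^b$ within distance $1$ of this tube is at most $n^{d\eps+o(1)}$. So w.o.p.\ there are at most $n^{(d+1)\eps}$ of them, and
\begin{equation}\label{eq:few}
F_t^{W'}(h)[\cT]\le F_t^W(h)+n^{(d+1)\eps}W' .
\end{equation}
First take $W'=n^a$. By Proposition \ref{prop:geom}(a) with $m=n$, the complement of $\cT$ is negligible. Since $\eps$ is arbitrary, we find that $F^W_t(h)-t\Lambda(h)\prec n^a$ for every $W\in[n^b,n^a]$. So Proposition \ref{prop:geom}(a) applies at every such level, and \eqref{eq:few} proves the lemma for general $W'$.
\end{proof}

\section{Estimates for the central moments}\label{sec: moments}
We can now lower the exponent. The comparison of two disjoint tubes in the next proof is in the spirit of Chatterjee's work on the KPZ relation \cite{C}.

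\begin{lemma}\label{lem:improve}
Let $\chi<a<1$, and put
\[
a'=a-\frac{(a-b)(3a-1)}{4a}\in(b,a).
\]
Then $\mathrm H(a)$ implies $\mathrm H(a'')$ for every $a''\in[a',a]$.
\end{lemma}
\begin{proof}
Take $W=n^b$ and $m=n^{b/a}$, so that $W=m^a$. For $t\le n$, the scale $n'=\lceil t\vee m\rceil$ satisfies $(n')^b\le W\le(n')^a$. Hence $\mathrm H(a)$ and Lemma \ref{lem:trunc}, both used at scale $n'$, give \eqref{eq:input}.

By Proposition \ref{prop:geom}(c) and stationarity, Corollary \ref{cor:sqrt} applies with $r=\ell(m)$. Let $\rho=n^\eps\ell(n)$, and choose $x$ with $3\rho\le|x|\le4\rho$. Then
\begin{equation}\label{eq:far}
F_t^W(x,h)-F_t^W(0,h)\prec W\sqrt{\rho/r}=n^{\eps/2}\,n^b\,(n/m)^{(1+a)/4}=n^{a'+\eps/2}.
\end{equation}
Let $X$ and $X'$ be these two free energies, each restricted to the tube of radius $\rho$ around its own line of velocity $v(h)$. By Proposition \ref{prop:geom}(a), the restriction changes them by $o(1)$ w.o.p. The tubes are more than $2$ apart at all times, so $X$ and $X'$ are independent and identically distributed. If $f_n(t,h)$ is a median of $F_t^W(h)$, then for $u\ge1$,
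\[
\P(|X-f_n(t,h)|>u+1)\le C\,\P(|X-X'|>u).
\]
Since $\eps$ is arbitrary, \eqref{eq:far} shows that $F_t^W(h)-f_n(t,h)\prec n^{a'}$.

By Lemma \ref{lem:trunc}, raising the truncation level to any $W'\in[n^{a''}/2,n^{a''}]$ changes the free energy by an amount $\prec n^{a''}$. So Lemma \ref{lem:means} applies with exponent $a''$. Its limit $\lambda(h)$ equals $\Lambda(h)$ by \eqref{eq:input}.
\end{proof}

The gain $a-a'$ is continuous and positive on $(\chi,1)$. Starting from Proposition \ref{prop:base}, finitely many applications of Lemma \ref{lem:improve} therefore give the following.

\begin{corollary}\label{cor:H}
The statement $\mathrm H(a)$ holds for every $a\in(\chi,1)$.
\end{corollary}

\subsection{Finishing the argument}
\begin{proof}[Proof of Theorem \ref{thm:tails}]
Note that $\kappa(a)=(\alpha-d/2)(a-\chi_\alpha)$ is increasing. Truncation lowers the free energies. So the bound on the lower tail follows from Corollary \ref{cor:H} and Proposition \ref{prop:geom}(b), used with $m=n$ and an exponent in $(\chi,a)$.

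\smallskip
\emph{Upper bounds.} Fix a small $\eps>0$. Choose $a-\eps=a_0<a_1<\dots<a_J=1-\eps$ with gaps at most $\eps$, and put
\[
W_i=n^{a_i},\qquad \cT_i=\{M_n\le n^{(1+a_i)/2+\eps/4}\}.
\]
Outside an event of probability $n^{-\kappa(a)+C\eps}$, the following three statements hold.
\begin{itemize}
\item For $i<J$, the paths in $\cT_{i+1}$ meet no weight above $W_i$. The paths that stay in $\{|x|\le Cn\}$ meet no weight above $W_J$. Both are first moment bounds.
\item The paths that leave $\{|x|\le Cn\}$ are negligible for $F_n(h)$, by Lemma \ref{lem:apriori}(i).
\item For $i\le J$, the complement of $\cT_i$ is negligible for $F_n^{W_i}(h)$, by $\mathrm H(a_i)$ and Proposition \ref{prop:geom}(a).
\end{itemize}
Then for $i<J$,
\[
F_n(h)[\cT_{i+1}\setminus\cT_i]=F_n^{W_i}(h)[\cT_{i+1}\setminus\cT_i]\le F_n(h)-n^c .
\]
The paths outside $\cT_J$ are handled in the same way. So the complement of $\cT_0$ is negligible for $F_n(h)$, and $F_n(h)=F_n^{W_0}(h)+o(1)$. Together with $\mathrm H(a_0)$, this proves \eqref{eq:tails} for $F_n$ and $M_n$. For $G_n(y)$ with $y=nv(h)$, use
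\begin{equation}\label{eq:GF}
G_n(y)-ng(y/n)\le F_{n-1}(h)-(n-1)\Lambda(h)+C .
\end{equation}

\emph{Lower bounds.} Suppose that \eqref{eq:tail} is an equality, and let $\rho=n^{(1+a)/2}$. Let $B$ be the event that there is a mark above $n^{a+\eps}$ at some point $(s,x)$ with
\[
n/3\le s\le2n/3,\qquad 2\rho\le|x-sv(h)|\le3\rho .
\]
Then $\P(B)=n^{-\kappa(a)-\alpha\eps+o(1)}$.

We use Corollary \ref{cor:H} and Proposition \ref{prop:geom}(b) as for the lower tail, together with \eqref{eq:g}. They show that w.o.p., for all such $s$ and all $x$ with $|x-sv(h)|\le4\rho$,
\[
G_s(x)+h\cdot x\ge s\Lambda(h)-Cn^a,\qquad F_{s,n}(x,h)\ge(n-s)\Lambda(h)-Cn^a .
\]
If $y=nv(h)$, the second bound also holds for $G_{s,n}(x,y)+h\cdot(y-x)$. On $B$, we restrict to the paths that collect the large mark, and get $\Delta_n\ge n^{a+\eps}/2$. This proves the first lower bound.

The event $\{F_n(h)[M_n\le\rho]\le n\Lambda(h)+n^a\}$ is independent of $B$, and its probability tends to $1$. When both events and the two bounds above hold, the set $\{M_n\le\rho\}$ is negligible. This proves the second lower bound.
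\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $X$ be either $|\Delta_n|$ or $M_n^2/n$, the latter under the annealed law. For $\chi<a<1$ and $p<\alpha-d/2$, Theorem \ref{thm:tails} gives
\[
n^{pa}\,\P(X>n^a)\le n^{pa-\kappa(a)+o(1)}\le n^{p\chi+o(1)} .
\]
Using a fine finite grid of values of $a$, we get $\E[X^p;X\le Cn]\le n^{p\chi+o(1)}$.

For larger values we use Lemma \ref{lem:apriori}(i), together with \eqref{eq:GF} and the bounds $\Delta_n\ge-Cn$ and $M_n^2/n\le4\cE+Cn$. They give
\[
\P(X>Cu)\le Cn^{1+d/2}u^{d/2-\alpha'}\qquad\text{for }u\ge n .
\]
Taking $\alpha'$ close to $\alpha$, this range contributes at most $n^{p-\kappa(1)+o(1)}\le n^{p\chi+o(1)}$. This proves \eqref{eq:upper}.

Now assume equality in \eqref{eq:tail} and $\chi=\chi_\alpha$. By Theorem \ref{thm:tails}, we have $|\Delta_n|\le n^{\chi+\eps}$ with probability tending to $1$, and $\Delta_n>n^{\chi+2\eps}$ with probability at least $n^{-C\eps}$. For any $z$, one of these two events forces $|\Delta_n-z|\ge n^\chi$. Likewise, $M_n\ge n^\xi$ with annealed probability at least $n^{-C\eps}$. This proves \eqref{eq:exact}.
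\end{proof}

\appendix
\section{Proof of Theorem \ref{thm:planar}}
We run the same iteration outside a small set of tilts. Path crossing takes the place of Proposition \ref{prop:geom}(c). We let $n$ range over powers of $2$, which is enough because all estimates cover every length $t\le n$.

Say that a statement holds for \emph{most} $h$ if, in each compact interval, it fails on a set of measure $O(n^{-c})$ for some $c>0$. Write $X\prec_*Y$ if, for all $\eps,D>0$ and for most $h$, we have $\P(|X|>n^\eps Y)\le n^{-D}$ for all values of the other parameters. Let $\mathrm H_*(a)$ be the statement $\mathrm H(a)$ with $\prec_*$ and $\cO=\R$.

The proofs of Lemma \ref{lem:means} and Corollary \ref{cor:sqrt} involve one tilt at a time. They lose only a factor $n^{O(\eps)}$ in the estimates and a fixed power of $n$ in the probabilities. Hence they remain valid in this setting. For Lemma \ref{lem:means}, one discards the exceptional tilts at all scales $2^in$, $i\ge0$.

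\subsection{Tubes}
Assume $\mathrm H_*(a)$, where $\chi<a<1$, and fix $\eps$ and $D$. By the Hardy--Littlewood maximal inequality, for most $h$ each of the intervals $h\pm[k,2k]$, $0<k\le1$, contains a tilt that is not exceptional. Suppose also that
\begin{equation}\label{eq:lambda}
\Lambda(h+k)-\Lambda(h)-v(h)k\le\lambda k^2\quad\text{for }|k|\le2k_0,\qquad\text{where }k_0=n^\eps\sqrt{n^{a-1}/\lambda}\le1 .
\end{equation}
Repeat the proof of Proposition \ref{prop:geom}(a), using non-exceptional tilts in $h\pm[k_0,2k_0]$. It shows that the paths leaving the tube of radius
\begin{equation}\label{eq:radius}
\rho=6\lambda nk_0=6n^\eps\sqrt{\lambda n^{1+a}}
\end{equation}
are negligible.

By the maximal inequality for the measure $\Lambda''$, the bound \eqref{eq:lambda} holds with $\lambda=n^\eps$ for most $h$. So Proposition \ref{prop:geom}(a) holds for most $h$, and hence so does Lemma \ref{lem:trunc}. As in Lemma \ref{lem:improve}, we obtain \eqref{eq:input} with $\prec_*$, for $W=n^b$ and $m=n^{b/a}$.

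From now on we use this value of $W$ and omit it. Fix a small $\eps$ and a large $D$, and call a tilt \emph{good} if it is not exceptional for \eqref{eq:input}.

\subsection{A partition of the tilts}
We first note that $\Lambda$ is not affine on any half-line; see \cite{M2} for sharp asymptotics at zero temperature. By symmetry, consider $h\to+\infty$, and put $\mu=\E\omega_1(0)-V(1)$.

On the one hand, $\Lambda(h)-h\to\mu$. Indeed, given $\delta>0$, for large $h$ only paths with at most $\delta n$ zero steps matter. Their entropy per step vanishes as $\delta\to0$. So their action is at most $n(\mu+o_\delta(1))$, by Hoeffding's inequality for weights truncated at a large constant and Lemma \ref{lem:animal} for the excess.

On the other hand, $\Lambda(h)-h>\mu$ for every $h$. To see this, choose in each block of $T$ steps the better of the two disjoint paths with steps $(1,1,\dots,1)$ and $(0,1,\dots,1)$. The mean gain per block is at least $c\sqrt T-C(h)$, which is positive for large $T$.

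Now put $\eta=n^{3\eps}m^{a-1}$ and $J=\lceil1/\eps\rceil$. A \emph{bend} is a triple of good tilts $k_1<k_2<k_3$ such that $\Lambda(k_2)$ lies at least $\eta$ below the chord of $\Lambda$ over $[k_1,k_3]$. Given a compact interval $K$, choose a compact interval $K'$ whose interior contains $2J+4$ points of the support of $\Lambda''$ on each side of $K$.

Cut $K'$ into \emph{pieces} from left to right, extending each piece as far as possible without a bend in its interior. Any two consecutive pieces together contain a bend. For large $n$, any fixed neighborhood of a support point contains a bend, so there are more than $2J$ pieces on each side of $K$.

Let $N=n^{c'}$, where $0<c'\le\eps$ is small enough. For most $h\in K$, the piece $I$ containing $h$ has the following properties.
\begin{itemize}
\item[(i)] The $2J$ nearest pieces on each side of $I$ have length at most $N|I|$. Indeed, the pieces violating this have total length at most $4J|K'|/N$.
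\item[(ii)] The tilts that are not good fill less than a fraction $1/N$ of $I$. This is Markov's inequality.
\end{itemize}
By (ii), there are good tilts within $2|I|/N$ of the ends and of the midpoint of $I$, and they do not form a bend. By convexity, $\Lambda$ is within $C\eta$ of an affine function between the outer two. So $\Lambda''$ has mass at most $CN\eta/|I|$ on the part of $I$ at distance more than $3|I|/N$ from the ends.

By the maximal inequality, outside a subset of $I$ of measure $C|I|/N$, the quadratic bound in \eqref{eq:lambda} holds for $|k|\le|I|/N$ with $\lambda=N^2\eta/|I|^2$. For this $\lambda$ we have $2k_0\le|I|/N$. Thus, for most $h$, the radius \eqref{eq:radius} satisfies
\begin{equation}\label{eq:ratio}
\rho\le n^{4\eps}\,r\,(n/m)^{(1+a)/2},\qquad\text{where }r=m^a/|I| .
\end{equation}

\subsection{Increments}
We compare with tilted polymers by crossing paths, as in \cite{CP}. Fix a good $h$ as above. By (i), there are $J$ successive bends to the right of $h$. Write $h_1<\dots<h_J$ for their right ends, and put $h_0=h$. Then $h_J-h\le CN|I|$.

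Outside an event of probability $n^{C-D}$, we have $|F_{s,s+u}(x,k)-u\Lambda(k)|\le n^\eps\sigma(u)$ for all $s,u\le n$ and $|x|\le n^2$, where $k$ is $h$ or any tilt in these bends. We work on this event. Fix $t\le n$, and set
\[
\phi_s(y)=hy+F_{s,t}(y,h),\qquad\tau_i=\lceil n^{1-i\eps}\vee m\rceil .
\]
We claim that for $0\le i\le J$, all $s\le t$, and all $y<y'$ of modulus at most $n^2-2in$,
\begin{equation}\label{eq:slope}
\phi_s(y')-\phi_s(y)\le h_i(y'-y)+3n^\eps\sigma(\tau_i).
\end{equation}
This is immediate when $t-s\le\tau_i$, and in particular for $i=0$. Assume it for $i-1$, and let $t-s>\tau:=\tau_i$. Let $k_1<k_2<k_3=h_i$ be the $i$-th bend, and let $z/\tau$ be the slope of its chord. Comparing with the tilt $k_2$ shows that, from any starting point,
\begin{align*}
F_\tau(k_1)[\gamma_\tau-\gamma_0>z-2]&\le\tau\Lambda(k_1)-\tau\eta/2,\\
F_\tau(k_3)[\gamma_\tau-\gamma_0<z]&\le\tau\Lambda(k_3)-\tau\eta/2 .
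\end{align*}
Here $\tau\eta\ge n^{3\eps}\tau^a$, while the error term in \eqref{eq:slope} for $i-1$ is at most $Cn^{2\eps}\tau^a$.

Fix $x$, and put $z'=\lfloor x+z\rfloor$. The quantity $\phi_s(x+1)$ is the free energy of $\tau$ steps from $x+1$ with terminal reward $\phi_{s+\tau}$. Since $h_{i-1}\le k_1$, the induction hypothesis compares this reward with the line of slope $k_1$ through its value at $z'$. Up to the error term, the reward lies below the line to the right of $z'$, and above it to the left. By the first bound, the paths ending to the right of $z'$ are negligible for $\phi_s(x+1)$. By the second bound, the paths ending to the left of $z'$ are negligible for
\[
\psi(x):=k_3x+F_{s,s+\tau}(x,k_3).
\]
A path from $x+1$ ending at or to the left of $z'$ must meet a path from $x$ ending at or to the right of $z'$. Exchanging their tails at the first meeting is injective and preserves the total action. Hence
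\[
\phi_s(x+1)+\psi(x)\le\phi_s(x)+\psi(x+1)+O(e^{-n^c}).
\]
Summing over $y\le x<y'$ proves \eqref{eq:slope}.

Take $i=J$ in \eqref{eq:slope}, and argue symmetrically with the bends to the left of $h$. Since $(h_J-h)r\le CNm^a$, we obtain
\[
|F_t(x,h)-F_t(0,h)|\le Cn^\eps W\qquad\text{for }|x|\le r\wedge n .
\]

\subsection{Conclusion}
Apply Corollary \ref{cor:sqrt} with $r\wedge n$, and use tubes of radius $\rho\wedge n$. This is allowed because a tube of radius $n$ contains all paths. By \eqref{eq:ratio}, we recover \eqref{eq:far} for most $h$, up to a factor $n^{O(\eps)}$. The rest of the proof of Lemma \ref{lem:improve} is unchanged. Starting from Proposition \ref{prop:base}, we conclude that $\mathrm H_*(a)$ holds for every $a\in(\chi,1)$.

The measures of the exceptional sets are summable over powers of $2$. By the Borel--Cantelli lemma, at almost every $h$, both $\mathrm H(a)$ and the conclusion of Proposition \ref{prop:geom}(a), with $m=n$ and $W=n^a$, hold for all rational $a\in(\chi,1)$. Apart from Lemma \ref{lem:apriori} and first moment bounds, these are the only inputs to the upper bounds for $F_n$ and $M_n$ in Section \ref{sec: moments}. This proves Theorem \ref{thm:planar}. \qed

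\end{document}
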